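# Taut splittings and the $L^2$-homology of locally indicable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a locally indicable group of type $\mathrm{FP}_2(\mathbb Q)$ with $b_1^{(2)}(G)=0$. We prove that, for every epimorphism $\phi\colon G\to\mathbb Z$, the number $b_1^{(2)}(\ker\phi)$ is the minimal complexity of a splitting of $G$ dual to $\phi$. The proof constructs a generalised tree from the $L^2$-cocycles of a finitely generated locally indicable group. The same tree shows that all higher $L^2$-homology of such a group is carried by its maximal subgroups with $b_1^{(2)}=0$. It follows that the fundamental group of a compact 2-complex with non-positive immersions has $b_2^{(2)}=0$.

## 1. Introduction

For a compact orientable irreducible 3-manifold with empty or toroidal boundary, Friedl and Lück [FL] showed that the Thurston norm of an epimorphism $\phi\colon\pi_1\to\mathbb Z$ is $b_1^{(2)}(\ker\phi)$. Kudlinska [Ku] asked for which groups the minimal complexity of a splitting dual to $\phi$ similarly defines a seminorm.

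An *admissible splitting dual to* an epimorphism $\phi\colon G\to\mathbb Z$ is an HNN decomposition $G=K*_A$ with $K\le\ker\phi$ and $K,A$ finitely generated. One exists whenever $G$ is of type $\mathrm{FP}_2(\mathbb Q)$ [BS]. Following [JKS], let $c(G;\phi)$ be the minimum of $b_1^{(2)}(A)$ over these splittings.

The equality $c(G;\phi)=b_1^{(2)}(\ker\phi)$, or its Euler characteristic version, is known for:

- the 3-manifold groups above [FL];
- non-free torsion-free two-generator one-relator groups [FLT, HK];
- one-ended coherent right-angled Artin groups [Ku], and finite graphs of free abelian groups of finite non-zero rank [TN];
- torsion-free virtually (finitely generated free)-by-cyclic groups [JKS].

The last result, due to Jaikin-Zapirain, Kudlinska and Sánchez-Peralta, settled a conjecture of Gardam and Kielak. They pose the general equality as [JKS, Problem 1].

We prove it for all *locally indicable* groups, that is, groups whose non-trivial finitely generated subgroups map onto $\mathbb Z$. No assumption on coherence, dimension or residual properties is needed. Call a non-trivial subgroup *$L^2$-independent* if its inclusion is injective on first $L^2$-homology, and *$L^2$-dense* if the inclusion is surjective on it (see §2). The trivial subgroup is also counted as independent.

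**Theorem A.** *Let $G$ be locally indicable of type $\mathrm{FP}_2(\mathbb Q)$, and let $\phi\colon G\to\mathbb Z$ be an epimorphism. There is an admissible splitting $K*_A$ dual to $\phi$ in which both associated subgroups are $L^2$-independent in $K$. If $b_1^{(2)}(G)=0$, then*
$$c(G;\phi)=b_1^{(2)}(\ker\phi).$$

Combined with [JKS, Theorem 1.1], this shows that $c(G;\cdot)$ extends to a polyhedral seminorm on $H^1(G;\mathbb R)$ when $b_1^{(2)}(G)=0$. Allowing several edges, as in [Ku], does not change the minimum (Remark 7.1).

Theorem A follows from a result on subgroups.

**Theorem B.** *Let $1\ne H\le G$ be finitely generated locally indicable groups. There is a finitely generated $A$ with $H\le A\le G$ such that $H$ is $L^2$-dense in $A$ and $A$ is $L^2$-independent in $G$.*

In particular, if $b_1^{(2)}(H)\le b_1^{(2)}(L)$ for all finitely generated $L$ between $H$ and $G$, then $H$ is $L^2$-independent. This solves [JKS, Problem 2] for finitely generated subgroups of locally indicable groups. It was known for free groups [Ja] and for torsion-free virtually free-by-cyclic groups [JKS].

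The method also determines the higher $L^2$-Betti numbers. An *$L^2$-component* of $G$ is a maximal non-trivial subgroup with $b_1^{(2)}=0$.

**Theorem C.** *Let $G$ be finitely generated and locally indicable, and let $\mathcal P$ represent the conjugacy classes of its $L^2$-components. Then*
$$b_n^{(2)}(G)=\sum_{P\in\mathcal P}b_n^{(2)}(P)\qquad\text{for all }n\ge2.$$
*Each $P$ is an ascending union of finitely generated subgroups with $b_1^{(2)}=0$.*

A combinatorial 2-complex $Y$ has *non-positive immersions* if every compact connected 2-complex that immerses in $Y$ has $\chi\le0$ or is simply connected. Following a suggestion of Gromov, Wise studied the relation between this property and the vanishing of $b_2^{(2)}$. Jaikin-Zapirain and Linton ask whether the two are equivalent for compact aspherical complexes [JL, Question 2]. We prove one implication in full.

**Theorem D.** *If a compact connected 2-complex $Y$ has non-positive immersions, then $b_2^{(2)}(\pi_1Y)=0$.*

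Consequently, if $Y$ is also aspherical and $\pi_1Y$ is virtually RFRS, then $\pi_1Y$ is virtually free-by-cyclic and coherent, by [FLS]. We do not address the converse of Theorem D, or the problems of [JKS] for groups that are not locally indicable.

**Method.** Cocycles give an affine action of $G$, as in Peterson–Thom [PT]. Expanding them as power series produces nested cuts (§3), in the spirit of Stallings, Dunwoody and Bergman [DD, Be]. These cuts need not be $G$-invariant, but their leading terms determine an invariant tree (§4). We compute the homology of that tree by trimming bands (§5), an idea adapted from Gaboriau's independent generators [Ga].

## 2. Preliminaries

Let $G\neq1$ be finitely generated and locally indicable. By [JLA], its Linnell ring $\mathcal D=\mathcal D(G)\supset\mathbb QG$ is a Hughes-free division ring. For $A\le G$ write $H_n(A)=H_n(A;\mathcal D)$. Then $b_n^{(2)}(A)=\dim_{\mathcal D}H_n(A)$, and independence and density refer to $H_1$.

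For a $G$-set $X$, put $I_X=\ker(\mathbb QX\to\mathbb Q)$. If $A\ne1$, then $H_0(A)=0$ and there is an exact sequence
$$0\to H_1(A)\to\mathcal D\otimes_{\mathbb QA}I_A\to\mathcal D\to0.\tag{1}$$
Thus $A$ is $L^2$-dense in $K$ exactly when every derivation $K\to\mathcal D$ vanishing on $A$ is zero. From now on, tensor products with $\mathcal D$ and Tor groups are over $\mathbb QG$.

### Power series

Fix a Conradian left order on $G$; one exists by local indicability. Let $V$ be the left $\mathbb QG$-module of formal series $\sum f_gg$ with well-ordered support. Write $\operatorname{val}f$ for the least element of the support, with $\operatorname{val}0=\infty$. Write $\langle f\rangle$ for the coefficient of $1$.

**Theorem 2.1** (Gräter [Gr, §8]). *The action of $\mathbb QG$ on $V$ extends to $\mathcal D$. For each $0\ne u\in\mathcal D$ there is an order-preserving bijection $\bar u$ of $G$ such that $\operatorname{val}(uf)=\bar u(\operatorname{val}f)$ for all $f\neq 0$.*

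The second assertion is Dubrovin's $v$-compatibility. For completeness, we deduce it from the first assertion and Gräter's normal form. That normal form gives an ordinal complexity on $\mathcal D$ with the following property. If $u$ is not a scalar multiple of a group element, then
$$u=g\Big(u_1+\sum_{t>1}tu_t\Big).$$
Here $g\in G$, the bracket is the expansion of an element of $\mathcal D(C)$ in the Malcev–Neumann ring $\mathcal D(C')((C/C'))$ of a convex jump $C'<C$, and $u_1\ne0$ has smaller complexity than $u$.

It suffices to show, for every $u\ne0$, that $\operatorname{val}(uf)$ compares with $\operatorname{val}(u\cdot1)$ as $\operatorname{val}f$ compares with $1$. One then applies this to all $u\gamma$ and $u^{-1}\gamma$ with $\gamma\in G$. We may take $g=1$.

Since $\mathbb QC\to\mathcal D(C)$ is a ring epimorphism, $\mathcal D(C)$ preserves the three summands of $V$ supported below, on and above $C$. For the same reason, it acts on the middle summand by multiplication of series. This proves the claim when $\operatorname{val}f\notin C'$. When $\operatorname{val}f\in C'$, we have $\operatorname{val}(uf)=\operatorname{val}(u_1f)$, and induction applies.

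**Lemma 2.2.**

(a) *For $u\in\mathcal D$, we have $\operatorname{val}(u\cdot1)\ge1$ if and only if $\langle u\cdot\gamma\rangle=0$ for all $\gamma>1$.*

(b) *Let $R$ be a square matrix over $\mathbb QG$ whose entries are supported on $\{g\ge1\}$. If its constant term is invertible, then $R$ is invertible over $\mathcal D$.*

*Proof.* (a) Assume $u\neq 0$. If $\bar u(1)\ge1$, then $\bar u(\gamma)>1$ for all $\gamma>1$. Otherwise $\gamma=\bar u^{-1}(1)$ satisfies $\gamma>1$ and $\langle u\cdot\gamma\rangle\ne0$.

(b) Suppose $Rw=0$ for a non-zero column $w$ over $\mathcal D$. Let $\gamma$ be the largest of the $\bar w_j^{-1}(1)$ with $w_j\ne0$. The column $w\cdot\gamma$ is supported on $\{g\ge1\}$ and has non-zero constant term. The constant term of $R$ annihilates that vector, a contradiction. ∎

### Two elementary lemmas

A *tail* of a well-ordered set $S$ is a subset $S_{\ge s}$ with $s\in S$. Two well-ordered sets have the same *tail class* if they have a common tail.

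**Lemma 2.3.** *Let $G$ act freely on a totally ordered set, preserving the order. The stabiliser of the tail class of a non-empty well-ordered subset $S$ is cyclic.*

*Proof.* Call $s\in S$ *good* for $g$ if $gS_{\ge s}$ is a tail of $S$. For each $g$ in the stabiliser, all sufficiently large $s$ are good.

Suppose $s$ is good and $gs>s$. By well-ordering and freeness, $gs'>s'$ for all $s'\in S_{\ge s}$. The sequence $g^ns$ is cofinal in $S$, since a supremum would be fixed. Call such elements $g$ positive. This defines a left order on the stabiliser, and cofinality shows that the order is Archimedean. By the Hölder–Conrad theorem, the stabiliser is abelian.

Fix a positive $g$ with a good point $s$. For any positive $g'$, the identity $g'=g^{-n}g'g^n$ with $n$ large shows that $s$ is good for $g'$. Hence $g'\mapsto g's$ embeds the positive cone in $S$, preserving order. The least positive element generates the stabiliser. ∎

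Two bipartitions of a set are *nested* if a side of one is disjoint from a side of the other.

**Lemma 2.4.** *Suppose pairwise nested bipartitions separate the points of a finite set with at least two elements. Then some side is a singleton.*

*Proof.* Take a minimal non-empty side. A bipartition splitting it would have a side properly contained in it. ∎

### The set $X$

Fix a non-trivial subgroup $H\le G$. Let $M$ be the quotient of $\mathcal D\otimes I_G$ by the span of the elements $1\otimes(a-1)$ with $a\in H$. By (1),
$$M\cong\operatorname{coker}\big(H_1(H)\to H_1(G)\big).$$
Let $d(g)\in M$ be the class of $g-1$. Then $G$ acts affinely on $M$ by $m\mapsto g\cdot m+d(g)$. Every $g\ne1$ has exactly one fixed point, namely $(1-g)^{-1}d(g)$.

Let $X$ be the $G$-set of all these fixed points. It contains $o=0$, which is fixed by $H$. For $x\in X$, the notation $gx$ always means the affine action.

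Choose a finite set $B\subset G$ such that the $d(b)$, $b\in B$, form a basis of $M$. Write $m=\sum_b m_bd(b)$ for $m\in M$.

**Lemma 2.5.**

(a) *A subgroup $1\ne A\le G$ fixes a point of $X$ if and only if the map $H_1(A)\to M$ is zero.*

(b) *A $\mathbb QG$-homomorphism $c\colon I_X\to V$ that vanishes on all $bo-o$, $b\in B$, is zero.*

*Proof.* (a) A fixed point is an $x$ with $d(a)=(1-a)\cdot x$ for all $a\in A$. It exists exactly when $\mathcal D\otimes_{\mathbb QA}I_A\to M$ factors through $\mathcal D$ in (1).

(b) The derivation $g\mapsto c(go-o)$ vanishes on $H$, so it factors through a $\mathcal D$-linear map $M\to V$. That map vanishes on a basis. If $gx=x$ with $g\ne1$, then $(1-g)c(x-o)=c(go-o)=0$, so $c(x-o)=0$. ∎

Sections 3–5 prove the central result.

**Theorem 2.6.** $\operatorname{Tor}_n(\mathcal D,I_X)=0$ *for all $n\ge1$. Consequently the map*
$$\bigoplus_{x\in G\backslash X}H_n(G_x)\longrightarrow H_n(G)$$
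*is injective for $n=1$ and bijective for $n\ge2$.*

The consequence follows from $0\to I_X\to\mathbb QX\to\mathbb Q\to0$ and Shapiro's lemma. We may assume $M\neq 0$, since otherwise $X$ is a point.

## 3. An invariant ultrametric

Order $B$ arbitrarily and order $E=G\times B$ lexicographically. The group $G$ acts freely on $E$, preserving the order. We call $e=(g,b)$ an *edge*, with endpoints $p_e=go$ and $q_e=gbo$.

For distinct $x,y\in X$, put
$$\nu(x,y)=\min\big\{\big(\operatorname{val}((y-x)_b\cdot1),\,b\big):(y-x)_b\ne0\big\}\in E,$$
and put $\nu(x,x)=\infty$. This function is symmetric and equivariant. It satisfies $\nu(p_e,q_e)=e$ and
$$\nu(x,z)\ge\min\{\nu(x,y),\nu(y,z)\}.$$

**Proposition 3.1.** *If $\nu(x,y)=e$, then, after possibly exchanging $x$ and $y$, we have $\nu(x,p_e)>e$ and $\nu(y,q_e)>e$.*

*Proof.* Let $\mathcal A$ be the set of functions $F\colon X\to\mathbb Q$ such that
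$$c_F(y-x):=\sum_{g\in G}\big(F(g^{-1}y)-F(g^{-1}x)\big)g$$
lies in $V$ for all $x,y\in X$. A union of two well-ordered subsets of $G$ is well-ordered, so $\mathcal A$ is an algebra under pointwise operations. Each $c_F$ is $\mathbb QG$-linear. Lemma 2.5(b) therefore gives:

> (∗) A function in $\mathcal A$ that takes equal values at the two endpoints of every edge is constant.

For $e=(g,b)$, define
$$F_e(x)=\langle(x-p_e)_b\cdot g^{-1}\rangle.$$
Then $c_{F_e}(y-x)=(y-x)_b\cdot g^{-1}$, so $F_e\in\mathcal A$. We have $F_e(p_e)=0$ and $F_e(q_e)=1$. At the two endpoints of any other edge $e'$, the function $F_e$ takes a common value, which we denote $F_e(e')$.

Applying (∗) to $F_e^2-F_e$ shows that $F_e$ takes only the values $0$ and $1$. Applying it again gives
$$\big(F_e-F_e(e')\big)\big(F_{e'}-F_{e'}(e)\big)=0\qquad(e\ne e').\tag{2}$$

By equivariance of $\nu$, it suffices to prove the proposition for $e=(1,b)$. For such an edge and any $z,z'\in X$, Lemma 2.2(a) gives
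$$\begin{aligned}\nu(z,z')\ge e&\iff F_{e'}(z)=F_{e'}(z')\text{ for all }e'<e,\\ \nu(z,z')>e&\iff F_{e'}(z)=F_{e'}(z')\text{ for all }e'\le e.\end{aligned}$$
Suppose $\nu(x,y)=e$. We may assume $F_e(x)=0$ and $F_e(y)=1$. Let $e'<e$. Then $F_{e'}(x)=F_{e'}(y)$. The first factor of (2) is non-zero at one of $x,y$, so this common value is $F_{e'}(e)$. Thus $x$ agrees with $p_e$, and $y$ with $q_e$, under every $F_{e'}$ with $e'\le e$. ∎

## 4. An invariant tree

Put $\mathbb B_e=\{x\in X:\nu(x,p_e)\ge e\}$. By Proposition 3.1, this ball is the disjoint union of its two *halves*, $\{x:\nu(x,p_e)>e\}$ and $\{x:\nu(x,q_e)>e\}$. We extend this bipartition to all of $X$.

Consider non-empty well-ordered sets $S\subset E$ without a maximum for which $\mathbb B_S=\bigcap_{e\in S}\mathbb B_e$ is non-empty. The set $\mathbb B_S$ depends only on the tail class of $S$.

If $g\ne1$ stabilises this class, its fixed point $z$ lies in $\mathbb B_S$. Otherwise $\nu(z,y)$ would be independent of $y\in\mathbb B_S$, and would be an edge fixed by $g$. By Lemma 2.3, we can therefore choose points $a(S)\in\mathbb B_S$ equivariantly and depending only on the tail class.

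The *walk* from $x$ to $y$ is the following transfinite sequence.

- Start at $x_0=x$.
- If $x_\alpha\ne y$, put $e_\alpha=\nu(x_\alpha,y)$. Let $x_{\alpha+1}$ be the endpoint of $e_\alpha$ with $\nu(x_{\alpha+1},y)>e_\alpha$.
- At a limit ordinal $\lambda$, put $x_\lambda=a(\{e_\alpha:\alpha<\lambda\})$.

The edges $e_\alpha$ strictly increase, so the walk reaches $y$. Its part from $x_\alpha$ onwards is the walk from $x_\alpha$ to $y$.

The walks from $x$ to different points of $\mathbb B_e$ coincide up to and including their first point in $\mathbb B_e$. Let $s_e(x)\in\{p_e,q_e\}$ be the endpoint lying in the same half as that first point. The two fibres of $s_e$ are the *half-spaces* of $e$. The construction is equivariant.

**Lemma 4.1.** *These bipartitions are pairwise nested. The endpoints of an edge are separated by no other edge. For $x\ne y$, the least edge separating $x$ from $y$ is $\nu(x,y)$.*

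*Proof.* Suppose $e'<e$ and the two balls meet. Then $\mathbb B_e$ lies in the half of $\mathbb B_{e'}$ containing one endpoint $q$ of $e'$. If $s_{e'}(x)\ne q$, the walk from $x$ to $p_e$ enters $\mathbb B_{e'}$ in the other half and next visits $q$. Hence $s_e(x)=s_e(q)$. This proves the first two assertions for this pair.

If $\mathbb B_e$ and $\mathbb B_{e'}$ are disjoint, they lie in different halves of $\mathbb B_n$, where $n=\nu(p_e,p_{e'})$. By the previous case, $s_e$ is constant on the half-space of $n$ containing $\mathbb B_{e'}$, and $s_{e'}$ is constant on the other. The two assertions follow again.

The edge $\nu(x,y)$ separates $x$ and $y$ by Proposition 3.1. Let $e<\nu(x,y)$. Either $x,y$ lie in the same half of $\mathbb B_e$, or both lie outside $\mathbb B_e$ and their walks to $p_e$ coincide after one step. In both cases $s_e(x)=s_e(y)$. ∎

Let $\vec E=G\times\vec B$ be the set of half-spaces, where $\vec B=B\times\{\pm\}$, ordered lexicographically. For $h\in\vec E$, write $\bar h$ for its complement. Label the endpoints of its edge so that $p_h\notin h$ and $q_h\in h$. Put
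$$[x,y]=\{h\in\vec E:x\notin h,\ y\in h\}.$$
By nestedness, this is a chain under inclusion. We say that $h$ comes *before* $h'$ if $h\supsetneq h'$. For $h\in[x,y]$, the parts before and after $h$ are $[x,p_h]$ and $[q_h,y]$.

An *interval* is a non-empty convex subset of some $[x,y]$. An interval carries two orders. The words *before, after, initial* and *final* refer to position along it. The words *smaller* and *least* refer to the order on $\vec E$.

**Lemma 4.2.** *Every interval has a least element.*

*Proof.* Cut the interval at one of its elements and reverse the second piece. This reduces the claim to a non-empty final part $\tau$ of some $[x,y]$. Suppose $\tau$ has no least element. We show that $\tau\subset[x_\alpha,y]$ throughout the walk from $x$ to $y$, which is absurd when $x_\alpha=y$.

Suppose $\tau\subset[x_\alpha,y]$. The least element of $[x_\alpha,y]$ belongs to the edge $e_\alpha$ and is not in $\tau$. Since $\tau$ is final, $\tau\subset[x_{\alpha+1},y]$.

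Let $\lambda$ be a limit and let $h\in\tau$ have edge $e$. For $\alpha<\lambda$ we have $\{h\}\cup[q_h,y]\subset[x_{\alpha+1},y]$. Hence $e>e_\alpha$ and $\nu(q_h,y)>e_\alpha$. The walk from $x$ to $q_h$ therefore passes through $x_\lambda$ and does not enter $\mathbb B_e$ earlier. So $s_e(x_\lambda)=s_e(x)$, and $h\in[x_\lambda,y]$. ∎

A *record* of an interval is an element smaller than every element before it. The records are well-ordered. Indeed, given a non-empty set of records, let $m$ be the least element of its convex hull. Some member of the set is at or after $m$, and it must equal $m$.

Two intervals have the same *germ* if they share a non-empty initial part. The records of a non-empty initial part form a tail of the records of the interval. Lemma 2.3 gives:

**Lemma 4.3.** *Stabilisers of germs are cyclic.*

Let $J\subset\mathbb Q^{\vec E}$ be the span of the indicator functions $1_\sigma$ of intervals. The intersection of two intervals is empty or an interval, and their difference is a union of at most two intervals. Thus any finite family of intervals can be refined into finitely many disjoint ones. In particular, the support of a non-zero element of $J$ has a least element.

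**Lemma 4.4.** *The $\mathbb QG$-module $I_X$ is a direct summand of $J$.*

*Proof.* The $(-1)$-eigenspace $J^-$ of $h\mapsto\bar h$ is a summand of $J$. Identify $x\in X$ with the indicator function $\chi_x$ of $\{h:x\in h\}$. Let $\hat X\supset X$ consist of the functions $\chi_x+1_\sigma-1_{\bar\sigma}$, where $\sigma$ is an initial part of some $[x,y]$. Differences of these functions span $J^-$.

On any finite set of half-spaces, a member of $\hat X$ agrees with some $\chi_{x'}$. The bipartitions induced on $\hat X$ are therefore nested. By Lemma 2.4, the members of $\hat X$ are linearly independent. Hence $J^-\cong I_{\hat X}$.

Suppose $g\ne1$ fixes $z\in\hat X\setminus X$, and let $x\in X$ be its fixed point. Then $g$ fixes the least element of the support of $z-\chi_x$, which is impossible. So $I_{\hat X}/I_X\cong\mathbb Q[\hat X\setminus X]$ is a free module, and the inclusion splits. ∎

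## 5. The homology of the interval module

We prove that $\operatorname{Tor}_n(\mathcal D,J)=0$ for $n\ge1$. By Lemma 4.4, this gives Theorem 2.6.

### A free presentation

The set of *sources* is the free $G$-set $\mathcal S=\vec E\sqcup(X\times G)$. For $v=(x,g)$, put $p_v=x$.

For $v\in\mathcal S$ and $h\in\vec E$, write $v\preceq h$ if $p_v\notin h$ and, when $v\in\vec E$, the element $v$ is the least element of $[p_v,q_h]$. Together with equality, this is a partial order on $\mathcal S$. It satisfies
$$v\preceq h,\quad u\in[p_v,q_h]\quad\Longrightarrow\quad v\preceq u.\tag{3}$$
If $v\preceq h$, the set $\{u:v\preceq u\preceq h\}$ consists of $v$ and those elements of $[p_v,q_h]$ that are smaller than all elements after them. By the argument for records, it is well-ordered by $\preceq$.

Let $T_v=\{h\in\vec E:v\preceq h\}$, and let $J_v$ be the span of the $1_\sigma$ with $\sigma\subset T_v$. The module
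$$\mathcal F=\bigoplus_{v\in\mathcal S}v\otimes J_v$$
is free over $\mathbb QG$ and maps onto $J$. Let $\mathcal Z$ be the kernel. We regard elements of $\mathcal F$ as functions $\vec E\to\mathbb Q\mathcal S$.

By refining intervals, we see that $\mathcal Z$ is spanned by the *bands*
$$(v-w)\otimes1_\sigma,\qquad v\ne w,\quad\sigma\subset T_v\cap T_w.$$
Restricting to a subinterval gives a *sub-band*. Let $\mathcal H\subset\mathcal Z$ be spanned by the elements $(v-h)\otimes f$ with $v\prec h$ and $f\in J_h$.

Call two sources $v,w\prec h$ equivalent if $v,w\preceq u\prec h$ for some $u$. This is transitive because the elements between a source and $h$ form a chain. The classes are the *branches at $h$*. Let $\beta_h$ be the linear map on $\mathbb Q\mathcal S$ sending each $v\prec h$ to its branch and every other source to $0$.

For $v\prec h$, let $\ell(v,h)$ be the order type of $\{u:v\preceq u\prec h\}$. For each branch $c$ at $h$, choose equivariantly a source $v_c\in c$ minimising $\ell(v_c,h)$. Put $j_c=v_c-h$.

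**Lemma 5.1.** *Fix $h\in\vec E$. The vectors $j_c$, for $c$ a branch at some $u\preceq h$, are linearly independent. Their span contains $v-h$ for every $v\prec h$. Consequently*
$$\mathcal H=\bigoplus_{h\in\vec E}\mathcal H^h,\qquad\mathcal H^h=\bigoplus_{c\text{ at }h}j_c\otimes J_h,$$
*and $\mathcal H$ is a free module.*

*Proof.* In a non-trivial relation, choose a $\preceq$-maximal $u$ at which a branch occurs, and apply $\beta_u$. If $c$ is a branch at $u$, then $\beta_u(j_c)=c$. If $c$ is a branch at $u'\prec u$, then $\beta_u(j_c)=0$. If $c$ is a branch at some $u'\preceq h$ incomparable with $u$, then $v_c\not\prec u$, and again $\beta_u(j_c)=0$. This proves independence.

For the span, induct on $\ell(v,h)$. Let $c$ be the branch of $v$, and choose $u$ with $v,v_c\preceq u\prec h$. Then
$$v-h=(v-u)-(v_c-u)+j_c.$$
Each of the first two terms is zero or has smaller $\ell$. The direct sum decomposition follows by evaluating at each half-space. ∎

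### Stages of a band

We need the following observation.

> (†) If $\sigma\subset T_v$ is an interval with least element $m$, and $v\preceq u\prec m$, then $u\prec h$ for all $h\in\sigma$.

If $u\notin\vec E$, then $u=v$ and this is clear. Otherwise $u$ is smaller than $m$, so $u\notin\sigma$. If $h$ is at or after $m$, then $m\preceq h$. If $h$ is before $m$, both $u$ and $h$ lie in $[p_v,q_m]$. Convexity puts $u$ before $h$, and (3) applies.

A *stage* of the band $(v-w)\otimes1_\sigma$ is an element $h\in\sigma$ with $\beta_h(v-w)\ne0$.

**Lemma 5.2.** *Consider a band on $\sigma$, and let $m$ be the least element of $\sigma$.*

(a) *The sub-band from $m$ onwards lies in $\mathcal H$ and has no stage other than possibly $m$.*

(b) *If $m$ is not a stage, the band has no stages and lies in $\mathcal H$.*

(c) *Every stage is a record of $\sigma$. A band with finitely many stages lies in $\mathcal H$.*

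*Proof.* For (a), the subinterval lies in $T_m$, and $v-w=(v-m)-(w-m)$. For (b), choose $u$ with $v,w\preceq u\prec m$, apply (†), and write $v-w=(v-u)-(w-u)$. The first assertion of (c) follows by applying (a) to the initial part ending at the stage. The second follows from (a) and (b) by induction. ∎

The stages are thus well-ordered, and larger stages come earlier along $\sigma$. Their order type is the *type* of the band.

A band is *reduced* if every non-empty initial part of its interval contains a stage. A band with a stage can be made reduced by discarding an initial part without stages. The discarded sub-band, and all its sub-bands, lie in $\mathcal H$.

A non-initial sub-band of a reduced band misses a tail of the stages. **It therefore has strictly smaller type.**

**Lemma 5.3.** $\operatorname{Tor}_n(\mathcal D,J)=0$ *for $n\ge2$.*

*Proof.* Let $\mathcal Z_\alpha$ be spanned by $\mathcal H$ and the bands of type less than $\alpha$. This is a continuous exhaustive filtration of $\mathcal Z$, with $\mathcal Z_1=\mathcal H$. It is preserved by $G$ and by pointwise multiplication by each $1_\tau$.

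For $\alpha\geq 1$ and a germ $\xi$, let $K_\xi\subset\mathcal Z_{\alpha+1}/\mathcal Z_\alpha$ be spanned by the reduced bands of type $\alpha$ with germ $\xi$. These subspaces span the quotient. If $\tau$ has germ $\xi$, then $1_\tau$ acts as the identity on $K_\xi$. Finitely many distinct germs have pairwise disjoint representatives, so the sum of the $K_\xi$ is direct.

By Lemma 4.3, the quotient is thus a direct sum of modules induced from cyclic subgroups. The ring $\mathcal D$ is flat over the group algebra of each such subgroup, being torsion-free over a principal ideal domain. Since $\mathcal H$ is free, transfinite induction gives $\operatorname{Tor}_n(\mathcal D,\mathcal Z)=0$ for $n\ge1$. ∎

It remains to show that $\mathcal D\otimes\mathcal Z\to\mathcal D\otimes\mathcal F$ is injective. For $Y\subset\mathcal Z$, write $\mathcal DY$ for the span of $1\otimes Y$ in $\mathcal D\otimes\mathcal Z$.

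### Trimming

**Lemma 5.4.** *Let $\zeta\in\mathcal D\otimes\mathcal Z$. There are bands $z_i=(v_i-w_i)\otimes1_{\sigma_i}$, $1\le i\le n$, each with infinitely many stages, such that:*

(i) *$\zeta\in\mathcal D\mathcal H+\sum_i\mathcal Dz_i$;*

(ii) *for each $h\in\vec E$, the vectors $\beta_h(gv_i-gw_i)$, indexed by the pairs $(g,i)$ for which $h$ is a stage of $gz_i$, are linearly independent.*

*Proof.* Choose bands $z_1,\dots,z_n$ such that $\zeta$ is in the $\mathcal D$-span of $\mathcal H$ and their sub-bands. First minimise $n$, and then minimise the tuple of types lexicographically. Each band has infinitely many stages, and we may assume it is reduced. Also $v_i,w_i\notin\sigma_i$: a source lying in $\sigma_i$ would be its first and least element, and Lemma 5.2(a) would leave at most one stage.

Suppose (ii) fails at $h$. Take a minimal relation
$$\sum_l\lambda_l\,\beta_h(g_lv_{i_l}-g_lw_{i_l})=0.$$
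Each vector is a difference of two distinct branches, so the relation is a cycle in a multigraph on the branches. Let $\rho_l$ be the initial part of $g_l\sigma_{i_l}$ ending at $h$. Its least element is $h$.

Suppose two of the vectors share a branch. By (†), their intervals lie in a common $T_u$ with $u\prec h$. They are then final parts of $[p_u,q_h]$, so one contains the other.

Choose $\rho$ minimal under inclusion among the $\rho_l$, say $\rho=\rho_1$. Following the cycle shows that every $\rho_l$ contains $\rho$. Indeed, if $\rho\subset\rho_l$ and $\rho_{l'}\subset\rho_l$, then $\rho$ and $\rho_{l'}$ are final parts of $\rho_l$, and minimality gives $\rho\subset\rho_{l'}$.

The vector $\sum_l\lambda_l(g_lv_{i_l}-g_lw_{i_l})$ is a combination of differences of these sources lying in a common branch at $h$. Lemma 5.2(b) gives
$$\sum_l\lambda_l(g_lv_{i_l}-g_lw_{i_l})\otimes1_\rho\in\mathcal H.\tag{4}$$

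Put $i=i_1$. Let $\mathcal N$ be the $\mathcal D$-span of $\mathcal H$, the sub-bands of the other $z_j$, and the non-initial sub-bands of $z_i$. Every initial sub-band of $z_i$ is congruent to $z_i$ modulo $\mathcal N$. So (4) gives
$$\Big(\sum\lambda_lg_l\Big)\otimes z_i\in\mathcal N,$$
where the sum is over those $l$ for which $i_l=i$ and $g_l^{-1}\rho$ is initial in $\sigma_i$. This sum includes $l=1$, and its elements $g_l$ are distinct. The coefficient is therefore invertible in $\mathcal D$. Hence $1\otimes z_i\in\mathcal N$, and so $\zeta\in\mathcal N$.

An expression for $\zeta$ in $\mathcal N$ uses only finitely many non-initial sub-bands of $z_i$. We can thus drop $z_i$ or replace it by a single non-initial sub-band. This contradicts minimality and proves (ii).

Finally, subdivide each $z_i$ into finitely many disjoint sub-bands so that (i) holds, and discard the pieces with finitely many stages. This preserves (ii). ∎

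### Leading terms

For $0\ne z\in\mathcal F$, let $m(z)$ be the least element of its support. Call $z$ *normalised* if $m(z)\in\{1\}\times\vec B$. Exactly one translate $z'$ of $z$ is normalised. The *leading term* of $z$ is
$$z'(m(z'))\otimes m(z')\in\mathbb Q\mathcal S\otimes\mathbb Q\vec B.$$

By Gaussian elimination, each finite-dimensional $\mathbb Q$-subspace of $\mathcal F$ has an *echelon basis*: a basis whose vectors $z(m(z))\otimes m(z)$ are linearly independent.

**Lemma 5.5.** *Elements $z_1,\dots,z_n\in\mathcal F$ with $\mathbb Q$-independent leading terms are $\mathcal D$-independent in $\mathcal D\otimes\mathcal F$.*

*Proof.* Normalise the $z_i$. Choose finitely many sources $v$ in distinct orbits, and finite-dimensional subspaces of the $v\otimes J_v$, which generate a submodule containing the $z_i$. Take echelon bases of these subspaces and normalise them. We obtain elements $y_1,\dots,y_N$ forming part of a $\mathbb QG$-basis of $\mathcal F$. Their leading terms are independent because $G$ acts freely on $\mathcal S$.

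Write $z_i=\sum_j a_{ij}y_j$ with $a_{ij}\in\mathbb QG$. Among the translates $gy_j$ occurring in this sum, those with least $m(gy_j)$ cannot cancel at that position. Hence every $a_{ij}$ is supported on $\{g\ge1\}$, and $\sum_j\langle a_{ij}\rangle y_j$ is normalised with the same leading term as $z_i$.

The rational matrix $(\langle a_{ij}\rangle)$ therefore has rank $n$. Apply Lemma 2.2(b) to a suitable $n\times n$ submatrix of $(a_{ij})$. ∎

**Proposition 5.6.** *The map $\mathcal D\otimes\mathcal Z\to\mathcal D\otimes\mathcal F$ is injective.*

*Proof.* By Lemma 5.5, it suffices to write each $\zeta\in\mathcal D\otimes\mathcal Z$ as a combination of elements of $\mathcal Z$ with independent leading terms. Take bands $z_i$ as in Lemma 5.4.

Let $\bar\beta_h$ be $\beta_h$ followed by projection to the vector space on the $G$-orbits of branches. By (ii) and freeness, the vectors
$$\omega(i,m)=\bar\beta_m(v_i-w_i),\qquad m\text{ a stage of }z_i,$$
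are linearly independent.

An expression for $\zeta$ as in (i) involves finitely many elements $j_c\otimes f$. Let $W_0$ be the span of the orbits of these branches $c$. Its intersection with the span of all the $\omega(i,m)$ lies in the span of $\omega(\Phi)$ for some finite set $\Phi$ of pairs. Put $W=W_0+\operatorname{span}\omega(\Phi)$. The vectors $\omega(i,m)$ with $(i,m)\notin\Phi$ are independent modulo $W$.

Define the submodule
$$\mathcal H_W=\{z\in\mathcal H:\bar\beta_h(z(h))\in W\text{ for all }h\}.$$
For $z=\sum j_c\otimes f_c$, we have $\beta_h(z(h))=\sum_{c\text{ at }h}f_c(h)c$. Thus $\mathcal H_W=\bigoplus_h(\mathcal H_W\cap\mathcal H^h)$, and
$$\zeta\in\mathcal D\mathcal H_W+\sum_i\mathcal Dz_i.\tag{5}$$

The least element $m_i$ of $\sigma_i$ is a stage, by Lemma 5.2(b). If $(i,m_i)\in\Phi$, cut off the sub-band from $m_i$ onwards. It lies in $\mathcal H_W$ by Lemma 5.2(a), so (5) persists. The remaining band still has infinitely many stages. After finitely many such steps, no $(i,m_i)$ lies in $\Phi$.

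Next choose finite-dimensional subspaces of $\mathcal H_W\cap\mathcal H^h$, for $h\in\{1\}\times\vec B$, whose $\mathcal D$-span accounts for the first term of (5). Let $y_1,\dots,y_r$ be the union of their echelon bases.

The leading terms of the $y_j$ are independent. To see this, express each $y_j(m(y_j))\otimes m(y_j)$ in the vectors $j_c\otimes h'$, where $c$ is a branch at some $u\preceq h'$. These vectors are independent by Lemma 5.1. Distinct pairs $(c,h')$ that occur lie in distinct $G$-orbits, so they remain distinct after normalisation.

Finally, apply the map $a\otimes h\mapsto\bar\beta_h(a)$. It sends the leading terms of the $y_j$ into $W$. It sends those of the $z_i$ to vectors independent modulo $W$. So the combined family has independent leading terms, and its $\mathcal D$-span contains $\zeta$. ∎

This completes the proof of Theorem 2.6.

## 6. Finitely generated approximations to stabilisers

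**Proposition 6.1.** *For every $x\in X$, the group $C=G_x$ is an ascending union of finitely generated subgroups $A_i$ such that each $H_1(A_i)\to H_1(C)$ is an isomorphism.*

*Proof.* We may assume $C\ne G$. For $y\ne z$ in $X$, let $\xi_z(y)$ be the germ of $[z,y]$, and call it a *direction at $z$*. We have $\xi_z(y)=\xi_z(y')$ exactly when $[z,y]$ meets $[z,y']$. A *turn at $z$* is an edge of the complete graph on these directions.

Send an oriented edge $(y,y')$ of the complete graph on $X$ to the oriented turn $(\xi_z(y),\xi_z(y'))$. Send it to zero if $z\in\{y,y'\}$ or the two directions agree. This defines a linear map $t_z$ on rational 1-chains.

Let $Z$ be the module of 1-cycles of the complete graph on $X$. It is spanned by triangles. For a triangle $\gamma$, we have $t_z(\gamma)=0$ unless $z$ is a vertex or the vertices lie in three distinct directions at $z$. In the latter case, every half-space containing two of the vertices contains $z$, and this determines $z$. So $t=\bigoplus_zt_z$ is a well-defined $\mathbb QG$-homomorphism from $Z$ to the module of finite chains of turns.

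Let $\Sigma$ be a finite symmetric generating set of $G$. Let $\Gamma$ be the graph on $Gx$ with edges $\{gx,gsx\}$ for $s\in\Sigma\setminus C$.

By Theorem 2.6, $\mathcal D\otimes Z$ embeds in $\mathcal D$ tensored with the module of 1-chains. As $\Gamma$ has finitely many orbits of edges, its cycles span a finite-dimensional subspace of $\mathcal D\otimes Z$. Each free orbit of turns contributes a summand $\mathbb QG\subset\mathcal D$ to the target of $t$. Hence only finitely many free orbits of turns occur in the images of cycles of $\Gamma$.

Form a $C$-graph $\Lambda$ on the directions at $x$, with the following edges:

- all turns with non-trivial stabiliser;
- the turns at $x$ in the finitely many free orbits just found;
- finitely many further $C$-orbits of turns, joining together the directions $\xi_x(sx)$ for $s\in\Sigma\setminus C$ and their translates by $\Sigma\cap C$.

Let $\Lambda_0$ be the component containing these last directions. We claim that $C$ preserves $\Lambda_0$. The group $C$ is generated by $\Sigma\cap C$ and the products $c=s_1\cdots s_n\in C$, with $n\ge2$, that have no proper non-empty prefix in $C$. Such a product gives a loop in $\Gamma$. Its image under $t_x$ is a chain in $\Lambda$ with boundary
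$$c\,\xi_x(s_n^{-1}x)-\xi_x(s_1x).$$
This proves the claim.

In $\Lambda_0$, collapse all turns with non-trivial stabiliser. The result is a connected $C$-graph with finitely many orbits of cells. So $C$ is generated by a finite set and finitely many vertex stabilisers $C_1,\dots,C_r$ of this graph; we list only the non-trivial ones.

The two directions of a collapsed turn have commensurable infinite cyclic stabilisers, by Lemma 4.3. Hence each $C_j$ contains and commensurates an infinite cyclic group $\langle a_j\rangle$.

Let $A_0$ be generated by the finite set and the $a_j$. Adjoin the elements of $\bigcup C_j$ one at a time to obtain $A_0\le A_1\le\cdots$ with union $C$. Let $\delta\colon A_i\to\mathcal D$ be a derivation vanishing on $A_0$. Each adjoined element $c$ satisfies $ca_j^m=a_j^nc$ for some $j$ and some $m,n\ne0$. Thus $(1-a_j^n)\delta(c)=0$, and $\delta=0$.

The maps $H_1(A_i)\to H_1(A_{i+1})$ are therefore surjections of finite-dimensional spaces. They are eventually isomorphisms, and their direct limit is $H_1(C)$. Discard the first finitely many terms. ∎

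## 7. Proofs of the main theorems

**Proof of Theorem B.** Construct $X$ from $H$, and let $C=G_o\ge H$. By Theorem 2.6, $H_1(C)\to H_1(G)$ is injective. By Lemma 2.5(a), its image equals that of $H_1(H)$. So $H$ is dense in $C$. Take for $A$ any subgroup from Proposition 6.1 that contains $H$. ∎

**Proof of Theorem C.** Assume $G\ne1$, and construct $X$ from an infinite cyclic subgroup $H$. Then $M=H_1(G)$. For each $x\in X$, the map $H_1(G_x)\to H_1(G)$ is zero by Lemma 2.5(a) and injective by Theorem 2.6. Thus $b_1^{(2)}(G_x)=0$.

Conversely, every non-trivial subgroup with $b_1^{(2)}=0$ fixes a unique point of $X$. The groups $G_x$ are therefore exactly the $L^2$-components. Apply Theorem 2.6 and Proposition 6.1. ∎

**Proof of Theorem A.** The reduction to Theorem B is due to [JKS]; we include the argument. Choose an admissible splitting $G=K*_A$, with stable letter $t$, that minimises $b_1^{(2)}(A)$.

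If $A$ is not independent in $K$, Theorem B gives a finitely generated $A^*$ with $A\le A^*\le K$ and $b_1^{(2)}(A^*)<b_1^{(2)}(A)$. Then $G$ is also an HNN extension over $A^*$, with base
$$K*_{tAt^{-1}}tA^*t^{-1}.$$
This contradicts minimality. By symmetry, $tAt^{-1}$ is also independent in $K$.

Now assume $b_1^{(2)}(G)=0$. If $A=1$, then $G=K*\mathbb Z$, which forces $K=1$, and the result is trivial. Otherwise, the Mayer–Vietoris sequence
$$H_1(A)\to H_1(K)\to H_1(G)=0$$
gives $b_1^{(2)}(K)\le b_1^{(2)}(A)$. Both edge inclusions therefore induce isomorphisms on $H_1$.

The group $\ker\phi$ is the fundamental group of a line of copies of $K$ amalgamated over copies of $A$. Since $H_0(A)=0$, the space $H_1(\ker\phi)$ is the colimit of a zigzag of isomorphisms. Hence $b_1^{(2)}(\ker\phi)=b_1^{(2)}(A)=c(G;\phi)$. ∎

**Remark 7.1 (several edges).** Let $G\not\cong\mathbb Z$ be as in Theorem A, with $b_1^{(2)}(G)=0$. Consider a finite one-vertex splitting with vertex group in $N=\ker\phi$, edge groups $A_e$ and stable letters $t_e$. Then
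$$b_1^{(2)}(N)\le\sum_e|\phi(t_e)|\,b_1^{(2)}(A_e).$$

Indeed, each $A_e$ is non-trivial, and $N$ is a graph of groups with vertex set $\mathbb Z$. Let $U^+$ and $U^-$ be the subspaces of $H_1(N)$ spanned by the images of the positive and the non-positive vertex groups. Each is mapped into itself by a generator of $G/N$. Since $H_1(N)$ is finite-dimensional, both are $G/N$-invariant, so both equal $H_1(N)$. By Mayer–Vietoris, $U^+\cap U^-$ is spanned by the images of the edge groups joining the two sets of vertices. There are $|\phi(t_e)|$ such edges of type $e$, which proves the inequality.

Thus Theorem A also computes the complexity defined in [Ku], whenever all non-trivial finitely generated subgroups $L\le G$ are of type FP with $\chi(L)=-b_1^{(2)}(L)$.

**Proof of Theorem D.** The group $G=\pi_1Y$ is locally indicable by Wise's theorem [Wi]. Suppose $b_2^{(2)}(G)>0$. Homology commutes with ascending unions, so Theorem C gives a finitely generated $A\le G$ with $H_1(A)=0$ and $H_2(A)\ne0$.

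Take a $K(A,1)$ with finite 1-skeleton. Adding finitely many of its 2-cells to this 1-skeleton gives a finite 2-complex $Z$ such that $H_1(Z;\mathcal D)=0$ and $H_2(Z;\mathcal D)\to H_2(A)$ is non-zero. Realise the homomorphism $\pi_1Z\twoheadrightarrow A\le G$ by a map $Z\to Y$.

After simplicial approximation, the tower construction [Ho] factors this map as
$$Z\to Y'\to Y,$$
where $Y'$ is compact and connected, the first map is $\pi_1$-surjective, and the second is a composite of coverings and inclusions of subcomplexes. In particular, $Y'\to Y$ is an immersion, and $\pi_1Y'$ maps onto $A$.

Since $A\ne1$, we have $H_0(Y';\mathcal D)=0$. Surjectivity on $\pi_1$ gives $H_1(Y';\mathcal D)=0$. The map $Z\to K(A,1)$ factors through $Y'$ up to homotopy, so $H_2(Y';\mathcal D)\ne0$. Therefore
$$\chi(Y')=\dim_{\mathcal D}H_2(Y';\mathcal D)>0,$$
while $\pi_1Y'\ne1$. This contradicts non-positive immersions. ∎
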